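\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\newcommand{\dL}{d_{\operatorname{Lip}}}
\newcommand{\PCf}{\mathbb{P}\mathcal{C}_{f}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Hh}{\mathbb{H}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Teich}{Teich}
\DeclareMathOperator{\Hit}{Hit}
\DeclareMathOperator{\Lin}{Lin}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Dil}{Dil}
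\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rankF}{rankF}
\DeclareMathOperator{\adim}{asdim}
\DeclareMathOperator{\sys}{sys}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}

\begin{document}
\title[Geodesic currents and the rank of Hitchin components]{Thick-thin coordinates for geodesic currents and the large-scale rank of Hitchin components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $S$ be a closed orientable surface of genus $g\geq2$. We classify the filling geodesic currents on $S$ up to uniformly bilipschitz equivalence of length spectra, and apply this to the Lipschitz metric on the $\PSL(n,\R)$ Hitchin components. Their large-scale geometry turns out to be the same for all $n\geq3$: up to a factor depending only on $n$ and $g$, the Hilbert length spectra of Hitchin representations are exactly those of convex real projective structures. For $n\geq 3$ the geometric rank is $8g-8$, while the flat rank is $8g-9$. The asymptotic dimension is finite for every $n\geq2$, and in particular for Teichm\"uller space. This answers two questions of Mart\'inez-Granado and Sapir. We also show that the quasi-isometry type of the space of projective filling currents determines the genus, and that its self quasi-isometries are close to mapping classes along each mapping class group orbit.
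\end{abstract}
\maketitle

\section{Introduction}

The \emph{rank} of a space of geometric structures counts the independent directions in which those structures can be deformed by a large amount. For the Teichm\"uller space $\Teich(S)$ of a closed orientable surface $S$ of genus $g\geq2$, it can be computed because the thick-thin decomposition describes every hyperbolic surface up to bounded error. Much less is known for the Hitchin component $\Hit_n(S)$, a cell of dimension $(n^2-1)(2g-2)$ consisting of representations $\rho\colon\pi_1(S)\to\PSL(n,\R)$. Such a representation gives each closed curve $\gamma$ a \emph{Hilbert length} $\ell_\rho(\gamma)$, the logarithm of the ratio between the largest and smallest moduli of the eigenvalues of $\rho(\gamma)$. Length spectra are compared by the \emph{Lipschitz metric}
\[
\dL(\rho,\rho')=\log\sup_\gamma\frac{\ell_{\rho'}(\gamma)}{\ell_\rho(\gamma)}+\log\sup_\gamma\frac{\ell_\rho(\gamma)}{\ell_{\rho'}(\gamma)},
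\]
which is induced from the space $\PCf(S)$ of projective filling geodesic currents. In this paper we describe every filling current up to bounded error, and determine which of the resulting models come from Hitchin representations. Table~\ref{table} lists the consequences for rank and asymptotic dimension next to the known values.

\begin{table}[h]
\centering\small
\begin{tabular}{llcclr}
\toprule
\textbf{Space}&\textbf{Metric}&\textbf{Rank}&\textbf{Flat rank}&\textbf{Asympt.\ dim.}&\textbf{References}\\
\midrule
$\Teich(S)$&Teichm\"uller&$3g-3$&$3g-3$&$D_g<\infty$&\cite{Min96,EMR,BBF}\\
$\PCf(S)$&Lipschitz&$\infty$&$\geq8g-9$&$\infty$&\cite{MGS}\\
\midrule
$\Teich(S)$&Lipschitz&$3g-3$&$3g-3$&\textbf{finite}&\cite{MGS}, Cor.~\ref{cor:teich}\\
$\Hit_n(S)$, $n\geq3$&Lipschitz&$\mathbf{8g-8}$&$\mathbf{8g-9}$&\textbf{finite}&Thm.~\ref{thm:rank}\\
\bottomrule
\end{tabular}
\medskip
\caption{The entries in bold are proved here. Throughout, $D_g$ denotes the asymptotic dimension of $\Teich(S)$ with the Teichm\"uller metric $d_T$.}
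\label{table}
\end{table}

\subsection{Thick-thin decompositions and rank for Teichm\"uller space}
Minsky~\cite{Min96} estimated extremal lengths from the thick-thin decomposition and proved the product region theorem for $d_T$. Choi--Rafi~\cite{CR} did the same for hyperbolic lengths and the Lipschitz metric. Lenzhen--Rafi--Tao~\cite{LRT} expressed both lengths in terms of a short marking, and deduced that the Lipschitz distance can be estimated using only marking curves. For singular flat metrics, Rafi~\cite{Raf} showed that each thick piece has its own scale, called its size.

The rank of $d_T$ was computed by Eskin--Masur--Rafi~\cite{EMR}. It can also be obtained from the dimension of asymptotic cones~\cite{Bow,Dur}, as in the work of Behrstock--Minsky on mapping class groups~\cite{BM}. Finiteness of $D_g$ is due to Bestvina--Bromberg--Fujiwara~\cite{BBF}, and Behrstock--Hagen--Sisto~\cite{BHS} proved that $D_g\leq5(3g-3)^2+3g-3$.

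\subsection{Geodesic currents and Hitchin representations}
Bonahon's geodesic currents~\cite{Bon} include hyperbolic structures. By work of Martone--Zhang~\cite{MZ}, they also include the length spectra of Hitchin and, more generally, positively ratioed representations. The Lipschitz metric was extended to $\PCf(S)$ by Sapir~\cite{Sap1}; see~\cite{CDPW} for Anosov representations.

Some parts of a thick-thin theory exist in this setting. Sapir~\cite{Sap2} compared a filling current with a hyperbolic metric on the simple curves lying in a thick piece. Zhang~\cite{Zha} and Martone--Zhang~\cite{MZ} bounded lengths from below by counting how often a curve passes between, and winds around, the curves of a pants decomposition. For Hitchin representations there are also one-sided comparisons of length spectra, due to Tholozan~\cite{Tho} and Gupta~\cite{Gup}.

Our starting point is the paper of Mart\'inez-Granado and Sapir~\cite{MGS}. They proved that $(\Teich(S),\dL)$ has rank $3g-3$, that simplices of currents have rank at most $8g-9$, and that $\PCf(S)$ has infinite rank. The last result uses the curves $a^kb$ in a pair of pants, which are central here too. In~\cite[Section~1.4]{MGS} they ask for the geometric and flat ranks of $\Hit_n(S)$, noting that its number of pants coordinates is quadratic in $n$. They also ask for an upper bound on the asymptotic dimension of $(\Teich(S),\dL)$.

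\subsection{Main results}
Our first theorem says that, from $n=3$ on, increasing $n$ produces no new length spectra at large scale.

\begin{theorem}\label{thm:collapse}
Let $N\geq2$ and $n\geq3$. There is $K=K(N,n,g)$ such that for every $\rho\in\Hit_N(S)$ there is $\rho'\in\Hit_n(S)$ with
\[
K^{-1}\ell_\rho(\gamma)\leq\ell_{\rho'}(\gamma)\leq K\ell_\rho(\gamma)\qquad\text{for every closed curve }\gamma.
\]
The same holds for every $\rho\colon\pi_1(S)\to\PGL(N,\R)$ whose Hilbert length is the intersection function of a filling current. In particular, any two of the spaces $\Hit_n(S)$, $n\geq3$, are at finite Hausdorff distance in $\PCf(S)$.
\end{theorem}

Recall that $\Hit_3(S)$ is the space of convex real projective structures on $S$~\cite{CG}. The theorem applies to every positively ratioed representation, and so to maximal representations into $\operatorname{PSp}(2m,\R)$, after composing with a Tits representation as in~\cite{MZ}.

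\begin{theorem}\label{thm:rank}
For every $n\geq3$,
\[
\rank(\Hit_n(S),\dL)=8g-8,\qquad\rankF(\Hit_n(S),\dL)=8g-9,
\]
and
\[
11g-11\leq\adim(\Hit_n(S),\dL)\leq D_g+5g-5.
\]
\end{theorem}

The two notions of rank, which agree for Teichm\"uller space, therefore differ for Hitchin components. The theorem also shows that $\Hit_n(S)$ is quasi-isometric neither to $\Teich(S)$ nor to $\PCf(S)$ when $n\geq3$. Our proof of the upper bound on asymptotic dimension includes the case $n=2$.

\begin{cor}\label{cor:teich}
We have $\adim(\Teich(S),\dL)\leq D_g+5g-5\leq5(3g-3)^2+8g-8$.
\end{cor}

These results rest on a description of arbitrary filling currents. A marking of $S$ consists of pants curves $\alpha$ and transverse curves $\beta_\alpha$. Each side $\sigma$ of a pants curve also has a sequence of curves $\tau_{\sigma,k}=a^kb$, which wind $k$ times around that side without crossing the pants curve. Together these are the \emph{test curves} of the marking. We call the function $k\mapsto i(\mu,\tau_{\sigma,k})$ the \emph{profile} of the current $\mu$ at $\sigma$.

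\begin{theorem}\label{thm:model}
There is $C=C(g)$ with the following properties.
\begin{enumerate}
\item Every filling current $\mu$ has a marking such that, for every current $\nu$,
\[
\sup_{\gamma\text{ closed curve}}\frac{i(\nu,\gamma)}{i(\mu,\gamma)}\leq C\sup_{\delta\text{ test curve}}\frac{i(\nu,\delta)}{i(\mu,\delta)}.
\]
\item There is a coarsely mapping class group equivariant map $\pi\colon\PCf(S)\to\Teich(S)$ with $d_T(\pi(\mu),\pi(\nu))\leq\frac12\dL(\mu,\nu)+C$.
\end{enumerate}
\end{theorem}

More precisely, Theorem~\ref{thm:length} computes the length of every closed curve from the lengths of the test curves, and Proposition~\ref{prop:allcurrents} lists the values that these can take. Profiles are essentially arbitrary concave functions. They are the only infinite-dimensional part of the model, and they allow one to recognize mapping class group orbits from the metric alone. Write $\MCG^\pm(S)$ for the extended mapping class group.

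\begin{theorem}\label{thm:qi}
Let $S,S'$ be closed orientable surfaces of genus at least $2$. Then $\PCf(S)$ and $\PCf(S')$ are quasi-isometric if and only if $S$ and $S'$ have the same genus. For every self quasi-isometry $\Psi$ of $\PCf(S)$ there is $\phi\in\MCG^\pm(S)$ such that $\dL(\Psi(\mu),\phi\mu)$ is bounded on each $\MCG^\pm(S)$-orbit.
\end{theorem}

\subsection{Further questions}
We have not determined the exact asymptotic dimension. The bounds in Theorem~\ref{thm:rank} coincide if $D_g=6g-6$. Our results also suggest the following questions.

\begin{question}
What are the ranks of the other higher Teichm\"uller spaces? For spaces of positively ratioed representations into a fixed group, Theorems~\ref{thm:collapse} and~\ref{thm:rank} give the upper bound $8g-8$.
\end{question}

\begin{question}
How does the best constant $K(N,3,g)$ in Theorem~\ref{thm:collapse} grow with $N$?
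\end{question}

\subsection*{Organization}
Section~\ref{sec:background} collects the results that we quote, and Section~\ref{sec:idea} outlines the argument. Theorem~\ref{thm:model} is proved in Sections~\ref{sec:markings} to~\ref{sec:projection}, and Theorem~\ref{thm:collapse} in Sections~\ref{sec:linear} and~\ref{sec:realize}. Section~\ref{sec:rank} proves Theorem~\ref{thm:rank} and Corollary~\ref{cor:teich}, and Section~\ref{sec:qi} proves Theorem~\ref{thm:qi}.

\section{Background}\label{sec:background}

The letter $C$ denotes constants depending only on $g$, except that in Sections~\ref{sec:linear} to~\ref{sec:rank} they may also depend on $N$ and $n$. We write $x\lesssim y$ for $x\leq Cy$, and $x\asymp y$ for $x\lesssim y\lesssim x$. Given $K\geq2$, we write $x\lesssim_Ky$ for $x\leq K^Cy$, and define $\asymp_K$ accordingly. All closed curves are essential. Two of them \textbf{cross} if their intersection number is positive.

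\subsection{Geodesic currents}
A \textbf{geodesic current} is a $\pi_1(S)$-invariant Radon measure on the space of geodesics of $\wt S$. Closed curves are currents, and their intersection number extends to a continuous bilinear pairing $i$~\cite{Bon}. We call $i(\mu,\gamma)$ the \textbf{$\mu$-length} of $\gamma$. A current is \textbf{filling} if and only if $\sys(\mu)=\inf_\gamma i(\mu,\gamma)$ is positive~\cite{BIPP}. In that case only finitely many closed curves have $\mu$-length below any given bound. For filling $\mu$ put
\[
\Dil(\mu,\nu)=\sup_\gamma\frac{i(\nu,\gamma)}{i(\mu,\gamma)},\qquad
h(\mu)=\limsup_{R\to\infty}\frac1R\log\#\{\gamma: i(\mu,\gamma)\leq R\}.
\]
The \textbf{entropy} $h(\mu)$ is positive and finite, and $h(t\mu)=h(\mu)/t$. The Lipschitz metric on $\PCf(S)$ is $\dL(\mu,\nu)=\log(\Dil(\mu,\nu)\Dil(\nu,\mu))$. It is proper~\cite{Sap1}, and the mapping class group acts metrically properly~\cite{EM}. Since $h(\mu)\leq\Dil(\mu,\nu)h(\nu)$, both dilatations are at least $1$ when the entropies agree. Hence
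\begin{equation}\label{eq:normalized}
\left|\log\frac{i(\mu,\gamma)}{i(\nu,\gamma)}\right|\leq\dL(\mu,\nu)\qquad\text{if }h(\mu)=h(\nu)=1.
\end{equation}

Give $S$ any hyperbolic metric. By~\cite[Section~4]{BIPP}, each current $\mu$ defines an invariant pseudometric $d_\mu$ on $\wt S=\Hh^2$ which is bounded on compact sets and additive along hyperbolic geodesics. Moreover, $i(\mu,\gamma)\leq d_\mu(x,\gamma x)$ for all $x$, with equality on the axis of $\gamma$. Thus a piecewise geodesic path on $S$ has a $\mu$-length $L_\mu$. For a closed path homotopic to $\gamma$ this is at least $i(\mu,\gamma)$, with equality for the closed geodesic.

\subsection{Hitchin representations}
A representation into $\PSL(n,\R)$ is \textbf{Fuchsian} if it is the holonomy of a hyperbolic structure followed by the irreducible representation of $\PSL(2,\R)$. The \textbf{Hitchin component} consists of the deformations of Fuchsian representations, up to conjugacy. We use three facts.
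\begin{enumerate}
\item[(H1)] For each Hitchin $\rho$ there is a unique current $\mu_\rho$ with $i(\mu_\rho,\cdot)=\ell_\rho$, and it is filling~\cite{MZ}. In metric statements we identify $\Hit_n(S)$ with its image in $\PCf(S)$.
\item[(H2)] There is a $\rho$-equivariant map $\zeta$ from $\partial\pi_1(S)$ to complete flags which sends the attracting point $\gamma^+$ of each $\gamma\neq1$ to the attracting flag of $\rho(\gamma)$. It satisfies $\zeta^p(x)\oplus\zeta^q(y)\oplus\zeta^r(z)=\R^n$ whenever $x,y,z$ are distinct and $p+q+r=n$~\cite{Lab}.
\item[(H3)] Given a pants decomposition, $\Hit_n(S)$ is parametrized by the eigenvalue data of the pants curves, by gluing parameters, and by a point of $\R^{(n-1)(n-2)}$ for each pair of pants $P$, called its internal parameter. The conjugacy class of $\rho|_{\pi_1(P)}$ depends only on the eigenvalue data of $\partial P$ and the internal parameter of $P$ (\cite{BD}, \cite[Section~3]{Zha}). If the eigenvalue data are fixed and all internal parameters tend to infinity, then so does the length of every curve that is not a power of a pants curve~\cite[Theorem~1.1]{Zha}.
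\end{enumerate}

\subsection{Rank, asymptotic cones, asymptotic dimension}
The \textbf{geometric rank} $\rank(X)$ is the supremum of the $m$ for which the cubes $[0,R]^m$ embed quasi-isometrically in $X$ with constants independent of $R$. The \textbf{flat rank} $\rankF(X)$ is the supremum of the $m$ for which $\R_+^m$ embeds quasi-isometrically. We refer to~\cite[Section~2]{MGS} for asymptotic cones and asymptotic dimension, and use the following results.
\begin{enumerate}
\item[(D1)] If $\rank(X)\geq m$, then some asymptotic cone of $X$ contains a bilipschitz copy of $[0,1]^m$. If $\rankF(X)\geq m$, the cone can be taken with a constant sequence of basepoints. (Base the cone at the images of the origin.)
\item[(D2)] Compact subsets of asymptotic cones of $(\Teich(S),d_T)$ have topological dimension at most $3g-3$ (\cite[Theorem~1.8]{Bow}, \cite[Theorem~1.1]{Dur}).
\item[(D3)] If a continuous map $X\to Y$ of compact metric spaces has fibers of dimension at most $m$, then $\dim X\leq\dim Y+m$~\cite[Theorem~VI.7]{HW}.
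\item[(D4)] Let $X\to Y$ be coarsely Lipschitz. If, for each $D$, the preimages of the balls of radius $D$ have asymptotic dimension at most $m$ uniformly, then $\adim X\leq\adim Y+m$~\cite{BDLM}.
\end{enumerate}

\section{Idea of proof of Theorems~\ref{thm:collapse} and~\ref{thm:rank}}\label{sec:idea}

\begin{enumerate}
\item Given $\mu$, we choose a pants decomposition greedily and draw a figure-eight in each pair of pants $P$. The figure-eights cut $S$ into annuli. Each crossing of a figure-eight costs, on average, a definite fraction of its length $s_P$. Closed geodesics can therefore be measured one annulus at a time.
\item Let $c_\alpha$ and $w_\alpha$ be the lengths of a pants curve and its transversal. The marking and the ratios $w_\alpha/c_\alpha$ define a point $\pi(\mu)$ of Teichm\"uller space.
\item If $\mu$ comes from a linear representation, each profile is comparable to $s_P+\log k+kc_\alpha$. The upper bound comes from the Cayley--Hamilton theorem and the lower bound from discreteness. Only the $5g-5$ numbers $c_\alpha$ and $s_P$ are then free to vary in a fiber of $\pi$, so the rank is at most $(3g-3)+(5g-5)$.
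\item Conversely, when $n\geq3$ we can prescribe $s_P$ using the internal parameters, and $w_\alpha$ by bending.
\item Multiplying all of $c_\alpha,s_P,w_\alpha$ by one number changes the projective class only through the term $\log k$. Within distance $R$ of a fixed basepoint, that term affects distances by $O(\log R)$. This is why the flat rank is smaller by one.
\end{enumerate}

\section{Short markings for geodesic currents}\label{sec:markings}

\subsection{Markings and coordinates}
Fix a pants decomposition of $S$. A \textbf{side} is a boundary component $\sigma$ of one of the pairs of pants $P$ obtained by cutting $S$. If $\sigma$ lies over the pants curve $\alpha$ we write $\sigma=(P,\alpha)$, although the two sides of $\alpha$ may belong to the same $P$. A \textbf{marking} $\mm$ consists of a pants decomposition and the following choices:
\begin{itemize}
\item for each pants curve $\alpha$, a \textbf{transversal} $\beta_\alpha$, that is, a simple closed curve which is disjoint from the other pants curves and crosses $\alpha$ minimally (once or twice);
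\item for each pair of pants $P$, one of its three figure-eight curves, $E_P$;
\item for each side $\sigma=(P,\alpha)$, standard generators $a,b$ of $\pi_1(P)$ such that $a$ represents $\sigma$, while $b$ and $ab^{-1}$ represent the other two boundary components. We put $\tau_{\sigma,k}=a^kb$ for $k\geq1$.
\end{itemize}
The \textbf{test curves} of $\mm$ are the curves $\alpha$, $\beta_\alpha$ and $\tau_{\sigma,k}$. The \textbf{coordinates} of a current $\mu$ are its circumferences, widths, sizes and profiles:
\[
c_\alpha=i(\mu,\alpha),\qquad w_\alpha=i(\mu,\beta_\alpha),\qquad s_P=i(\mu,E_P),\qquad f_\sigma(k)=i(\mu,\tau_{\sigma,k}).
\]
We write $c_\alpha(\mu)$, and so on, when several currents are present. The Dehn twist about $\alpha$ is $T_\alpha$.

\begin{defi}
A marking is \textbf{$K$-short} for a filling current $\mu$ if
\begin{enumerate}
\item[(S1)] for each $P$, every closed curve crossing $E_P$ has $\mu$-length at least $s_P/K$;
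\item[(S2)] for each $\alpha$, every closed curve crossing $\alpha$ has $\mu$-length at least $w_\alpha/K$.
\end{enumerate}
\end{defi}

There are finitely many markings up to the action of the mapping class group. We fix a hyperbolic metric for one marking in each orbit and transport it to the others. When working with $\mm$ we realize curves as geodesics in this \textbf{reference metric}. All auxiliary choices below are transported in the same way, so constants depending on them depend only on $g$.

\subsection{Figure-eights and annuli}

\begin{lem}\label{lem:graph}
Let $\mu$ be a current, let $Y$ be a component of $S$ cut along a possibly empty geodesic multicurve, and let $\gamma$ be a closed geodesic meeting the interior of $Y$. Put $L=i(\mu,\gamma)$ if $\gamma$ does not cross $\partial Y$, and $L=i(\mu,\gamma)+i(\mu,\partial Y)$ if it does. If $Y$ is a pair of pants, its figure-eights have $\mu$-length at most $6L$. Otherwise $Y$ contains a non-peripheral simple closed curve of $\mu$-length at most $4L$.
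\end{lem}

\begin{proof}
This is clear if $\gamma$ is a power of a simple curve inside $Y$, so assume it is not. Let $\Theta$ be the image of $\gamma$ if $\gamma\subset Y$. Otherwise let $\Theta$ be the union of an arc of $\gamma$ in $Y$ with the boundary components containing its endpoints. Then $\Theta$ is a connected graph of total $\mu$-length at most $L$. The image of $\pi_1(\Theta)$ in $\pi_1(Y)$ contains elements with distinct axes, so it is not abelian.

A maximal tree of $\Theta$ gives generators of $\mu$-length at most $2L$, one for each remaining edge. Two of them, $u$ and $v$, do not commute, so they freely generate a free subgroup. A regular neighborhood $Z$ of the tree and these two edges is therefore a $\pi_1$-injective subsurface of Euler characteristic $-1$. If $Z$ is a one-holed torus, then $u$ is simple and non-peripheral in $Y$. Otherwise $Z$ is a pair of pants with boundary curves $u$, $v$ and $uv^{\pm1}$. Either one of these is non-peripheral in $Y$, or $Z$ is isotopic to $Y$. In the last case the figure-eights of $Y$ are words of length at most three in $u$ and $v$.
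\end{proof}

The geodesic $E_P$ has one double point and cuts $P$ into three annuli. A closed geodesic thus crosses $E_P$ if and only if it meets the interior of $P$. The union $E=\bigcup E_P$ cuts $S$ into open annuli $A_\alpha$, one around each pants curve.

Fix $\alpha$, with sides $\sigma=(P,\alpha)$ and $\sigma'=(Q,\alpha)$. Let $\wt A$ be a lift of $A_\alpha$ and let $a$ generate its stabilizer. The set $\wt A$ is convex, since it is a complementary region of a family of complete geodesics. It contains the axis of $a$ and is bounded by two broken lines, one on each side. Choose lifts $x$ and $y$ of the double points of $E_P$ and $E_Q$ on these two lines. One period of the first line runs over each edge of $E_P$ at most once. Hence each point of that line is within $d_\mu$-distance $s_P$, and bounded hyperbolic distance, of some $a^jx$. Similarly,
\begin{equation}\label{eq:words}
c_\alpha\leq d_\mu(x,ax)\leq s_P,\qquad d_\mu(x,ux)\lesssim|u|\,s_P\quad\text{for }u\in\pi_1(P).
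\end{equation}
Here $\pi_1(P)$ is the stabilizer of the lift of $P$ containing $x$, and $|u|$ is word length. The same statements hold for $y$ and $Q$. For integers $k\geq0$ and $t$, put
\[
F_\sigma(k)=s_P+d_\mu(x,a^kx),\qquad G_\alpha(t)=s_P+s_Q+d_\mu(x,a^ty).
\]
We orient $a$ so that $T_\alpha^t$ carries the image of $[x,y]$ in $S$ to that of $[x,a^ty]$, up to homotopy relative to endpoints.

\begin{lem}\label{lem:annulus}
The following hold for every current $\mu$ and every marking.
\begin{enumerate}
\item $F_\sigma$ is concave and nondecreasing, and $s_P+kc_\alpha\leq F_\sigma(k)\leq2G_\alpha(0)+kc_\alpha$.
\item $f_\sigma(k)\asymp F_\sigma(k)$ for $k\geq1$. In particular $f_\sigma(1)\asymp s_P$.
\item $|G_\alpha(t)-G_\alpha(t')|\leq c_\alpha|t-t'|\leq G_\alpha(t)+G_\alpha(t')$.
\item $i(\mu,T_\alpha^t\beta_\alpha)\lesssim G_\alpha(t)$ and $G_\alpha(0)\lesssim w_\alpha+s_P+s_Q$.
\item If $\gamma$ crosses $\alpha$, then $\inf_ti(\mu,T_\alpha^t\beta_\alpha)\lesssim i(\mu,\gamma)+s_P+s_Q$.
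\end{enumerate}
\end{lem}

\begin{proof}
The points $a^jx$ lie in order on a curve equidistant from the axis, so they are in convex position. For $k\geq1$ the segments $[x,a^kx]$ and $[ax,a^{k+1}x]$ therefore meet. The triangle inequality at a common point gives $F_\sigma(k+1)+F_\sigma(k-1)\leq2F_\sigma(k)$. A nonnegative concave sequence is nondecreasing.

Let $z$ be the point where $[x,y]$ meets the axis. Paths through $z$ and $a^kz$ give the upper bound in (1), and the lower bound is $d_\mu(x,a^kx)\geq i(\mu,a^k)$. The same two arguments, applied to $[x,a^{t'}y]$, prove (3).

For (2), we may replace $a$ by its inverse and assume that $\tau_{\sigma,k}=a^kb$. Then $f_\sigma(k)\leq d_\mu(x,a^kx)+d_\mu(x,bx)\lesssim F_\sigma(k)$. Lemma~\ref{lem:graph} gives $s_P\leq6f_\sigma(k)$, which proves the reverse inequality for bounded $k$. As $k\to\infty$, the axis of $a^kb$ converges to the geodesic from $b^{-1}a^-$ to $a^+$, which starts outside the closure of $\wt A$ and ends inside $\wt A$. Its translate by $a^{-k}$ is the axis of $ba^k$, which converges to the geodesic from $a^-$ to $ba^+$. So for large $k$ the axis of $a^kb$ enters $\wt A$ within bounded hyperbolic distance of $x$, and leaves within bounded distance of $a^kx$. Both points are on the boundary line through $x$, so their $d_\mu$-distances to $x$ and $a^kx$ are at most $Cs_P$. The segment between them is at most one period of the axis. Hence $d_\mu(x,a^kx)\leq f_\sigma(k)+Cs_P$, and (2) follows.

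The curve $\beta_\alpha$ is homotopic to an edge path of bounded length in the union of $E_P$, $E_Q$ and the image of $[x,y]$. Applying a twist supported in $A_\alpha$ gives the first part of (4). A geodesic $\gamma$ crossing $\alpha$ has a subarc that traverses $A_\alpha$. Moving its endpoints along $\partial\wt A$ shows that $G_\alpha(t)\leq i(\mu,\gamma)+2s_P+2s_Q$ for some $t$, which proves (5). For $\gamma=\beta_\alpha$ this $t$ is bounded, so (3) and~\eqref{eq:words} give the second part of (4).
\end{proof}

A curve crossing $\alpha$ also crosses $E_P$ and $E_Q$. Part (5) therefore has the following consequence.

\begin{cor}\label{cor:twist}
Let $\mu$ be filling, and suppose that $\mm$ satisfies \textup{(S1)} with constant $K$. If each $\beta_\alpha$ is replaced by a $\mu$-shortest curve of the form $T_\alpha^t\beta_\alpha$, the resulting marking is $CK$-short.\qed
\end{cor}

\subsection{Existence of short markings}
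We use the minimal pants decompositions of~\cite{MZ}.

\begin{prop}\label{prop:exist}
There is $K_0=K_0(g)\geq2$ such that every filling current has a $K_0$-short marking.
\end{prop}

\begin{proof}
Choose $\alpha_1,\dots,\alpha_{3g-3}$ in turn, each a $\mu$-shortest simple closed curve disjoint from and different from its predecessors. Complete these curves to a marking in any way. Suppose that $\gamma$ crosses $E_P$. Let $Y_j$ be the component containing $P$ of $S$ cut along $\alpha_1,\dots,\alpha_j$, with $Y_0=S$. If $Y_{j+1}\neq Y_j$, then $Y_j$ is not a pair of pants, and Lemma~\ref{lem:graph} gives
\[
i(\mu,\alpha_{j+1})\leq4\bigl(i(\mu,\gamma)+i(\mu,\partial Y_j)\bigr).
\]
By induction $i(\mu,\partial P)\lesssim i(\mu,\gamma)$. Lemma~\ref{lem:graph} with $Y=P$ then gives $s_P\lesssim i(\mu,\gamma)$. This is (S1), and Corollary~\ref{cor:twist} completes the proof.
\end{proof}

From now on, \textbf{short} means $K_0$-short.

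\section{The length formula}\label{sec:length}

\subsection{Counting crossings}
Condition (S1) bounds the length of a curve that crosses $E_P$ at least once. The next lemma improves this to a bound that is linear in the number of crossings.

\begin{lem}\label{lem:count}
If $\mm$ is $K$-short for $\mu$, then $s_P\,i(\gamma,E_P)\lesssim K^2\,i(\mu,\gamma)$ for every closed curve $\gamma$.
\end{lem}

\begin{proof}
Among any three lifts of $E_P$, two are disjoint. Otherwise the three would either pass through one point or bound a compact triangle, whereas $E_P$ has no triple point and no complementary disk.

Orient $E_P$. Fix a lift $\wt E$ and a half-open period $I\subset\wt E$. Since $d_\mu$ is additive along $I$, we can partition $I$ into $q=\lceil2K\rceil$ sets of $d_\mu$-diameter at most $s_P/2K$. Each crossing of the axis of $\gamma$ with a lift of $E_P$ is at a point $u_jp_j$ of a lift $u_j\wt E$, where $u_j\in\pi_1(S)$ and $p_j\in I$.

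Let $J$ be a segment of the axis containing $4q+1$ crossings. Three of them have the same sign and have their points $p_j$ in the same set of the partition. Two of the corresponding lifts, say $u_1\wt E$ and $u_2\wt E$, are disjoint. The axis crosses both with the same sign, so $u=u_2u_1^{-1}$ maps a half-plane bounded by $u_1\wt E$ strictly into itself. The axis of $u$ therefore crosses $u_1\wt E$, and (S1) gives
\[
\frac{s_P}K\leq i(\mu,u)\leq d_\mu(u_1p_1,u_2p_1)\leq L_\mu(J)+\frac{s_P}{2K}.
\]
So $L_\mu(J)\geq s_P/2K$. To conclude, sum over disjoint segments $J$ in $m$ periods of the axis, divide by $m$, and let $m\to\infty$.
\end{proof}

\subsection{Lengths of closed curves}
Call a closed geodesic \textbf{generic} if it is not a power of a pants curve or of some $E_P$. The graph $E$ cuts a generic geodesic into arcs $e$, each lying in some $A_\alpha$. Let $k(e)\geq1$ be the length of $e$ in the reference metric, rounded up to an integer. Define
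\[
W_\mu(e)=\begin{cases}
f_\sigma(k(e))&\text{if both ends of $e$ are on the side $\sigma$ of $\alpha$},\\
w_\alpha+c_\alpha k(e)&\text{if $e$ crosses $\alpha$}.
\end{cases}
\]
Let $s_\mu(e)$ be the sum, over the two ends of $e$, of the $\mu$-length of the figure-eight containing that end.

\begin{theorem}\label{thm:length}
Let $\gamma$ be generic. For every current $\nu$ we have $i(\nu,\gamma)\lesssim\sum_e\bigl(W_\nu(e)+s_\nu(e)\bigr)$. If $\mm$ is $K$-short for $\mu$, then $s_\mu(e)\lesssim_KW_\mu(e)$ and
\[
i(\mu,\gamma)\asymp_K\sum_eW_\mu(e).
\]
\end{theorem}

\begin{proof}
Lift $e$ to a chord of $\wt A$. Move its endpoints along $\partial\wt A$, by at most one period, to the orbits of $x$ and $y$. After translating, and exchanging the sides if necessary, they become $x$ and either $a^tx$ or $a^ty$, with $1+|t|\asymp k(e)$. The triangle inequality gives, for every current $\nu$,
\begin{equation}\label{eq:arc}
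L_\nu(e)+s_\nu(e)\asymp F_\sigma(|t|)\quad\text{or}\quad L_\nu(e)+s_\nu(e)\asymp G_\alpha(t),
\end{equation}
respectively, where $F_\sigma$ and $G_\alpha$ are computed for $\nu$. Since $F_\sigma$ is concave and nondecreasing, and $F_\sigma(1)\leq2F_\sigma(0)$, we have $F_\sigma(|t|)\asymp F_\sigma(k(e))\asymp f_\sigma(k(e))$. Parts (3) and (4) of Lemma~\ref{lem:annulus} give $G_\alpha(t)\lesssim W_\nu(e)+s_\nu(e)$. Summing over $e$ proves the first claim.

Now let $\mm$ be $K$-short for $\mu$. The curve $\beta_\alpha$ crosses $E_P$ and $E_Q$, so $s_P,s_Q\leq Kw_\alpha$. Together with $f_\sigma\gtrsim s_P$, this gives $s_\mu(e)\lesssim_KW_\mu(e)$. By Lemma~\ref{lem:annulus}(4) and (S2),
\[
G_\alpha(0)\lesssim_Kw_\alpha\lesssim_KG_\alpha(t).
\]
Lemma~\ref{lem:annulus}(3) and $c_\alpha\leq s_P$ then give $c_\alpha(1+|t|)\lesssim_KG_\alpha(t)$. Hence $L_\mu(e)+s_\mu(e)\asymp_KW_\mu(e)$ in both cases of~\eqref{eq:arc}. Finally $\sum_eL_\mu(e)=i(\mu,\gamma)$, and by Lemma~\ref{lem:count},
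\[
\sum_es_\mu(e)\leq2\sum_Ps_P\,i(\gamma,E_P)\lesssim_Ki(\mu,\gamma).\qedhere
\]
\end{proof}

With Proposition~\ref{prop:exist}, the next corollary proves Theorem~\ref{thm:model}(1). It extends to currents the candidate curve theorem of~\cite{LRT}.

\begin{cor}\label{cor:test}
If $\mm$ is $K$-short for $\mu$, then every current $\nu$ satisfies
\[
\Dil(\mu,\nu)\lesssim_K\sup_{\delta\text{ test curve}}\frac{i(\nu,\delta)}{i(\mu,\delta)}.
\]
\end{cor}

\begin{proof}
Let $M$ be the supremum. Then $W_\nu(e)\leq MW_\mu(e)$, and $s_P(\nu)\lesssim Ms_P(\mu)$ by Lemma~\ref{lem:annulus}(2). Theorem~\ref{thm:length} gives the required bound for generic curves. For the others it follows from the bounds on $c_\alpha$ and $s_P$.
\end{proof}

\begin{cor}\label{cor:dual}
If $\mm$ is $K$-short for $\mu$, then every simple closed curve $\gamma$ satisfies
\[
w_\alpha\,i(\gamma,\alpha)+c_\alpha\,i(\gamma,\beta_\alpha)\lesssim_Ki(\mu,\gamma).
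\]
Moreover, $i(\mu,T_\alpha^t\beta_\alpha)\asymp_Kw_\alpha+c_\alpha|t|$.
\end{cor}

\begin{proof}
The first claim is clear for pants curves, so let $\gamma$ be generic. Each crossing with $\alpha$ lies on its own arc $e$, and that arc has $W_\mu(e)\geq w_\alpha$.

An arc $e$ in $A_\alpha$ crosses $\beta_\alpha$ at most $Ck(e)$ times, and $W_\mu(e)\gtrsim c_\alpha k(e)$. Suppose instead that $e\subset A_{\alpha'}$ with $\alpha'\neq\alpha$. The curve $\beta_\alpha$ avoids a definite neighborhood of $\alpha'$. A lift of $e$ stays within bounded distance of a lift of $\alpha'$, so all of $e$ but two segments of bounded length lies in that neighborhood. Hence $e$ crosses $\beta_\alpha$ at most $C$ times. If it does so at all, it enters a half of $A_{\alpha'}$ lying in $P$ or $Q$. It then has an end on $E_P$ or $E_Q$, so $c_\alpha\leq s_\mu(e)\lesssim_KW_\mu(e)$. Summing over $e$ proves the first claim.

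Since $i(T_\alpha^t\beta_\alpha,\beta_\alpha)\geq|t|$, this gives the lower bound in the second claim. The upper bound follows from parts (3) and (4) of Lemma~\ref{lem:annulus}.
\end{proof}

\subsection{The coordinates that occur}
We record the intersection numbers among test curves. For $\sigma=(P,\alpha)$,
\begin{equation}\label{eq:tau}
i(\tau_{\sigma,j},\tau_{\sigma,k})\asymp\min\{j,k\},\qquad i(\tau_{\sigma,k},\beta_\alpha)\lesssim k;
\end{equation}
for the first estimate see~\cite[Section~11]{MGS}. All other pairs of test curves have bounded intersection number, because $\tau_{\sigma,k}$ can be drawn independently of $k$ outside a thin collar of $\sigma$.

\begin{prop}\label{prop:allcurrents}
Consider positive numbers $c_\alpha,w_\alpha,s_P$ and concave sequences $(\varphi_\sigma(k))_{k\geq0}$ such that, for each side $\sigma=(P,\alpha)$,
\[
\varphi_\sigma(0)=0,\qquad\varphi_\sigma(1)=s_P\leq w_\alpha,\qquad kc_\alpha\leq\varphi_\sigma(k)\leq w_\alpha+kc_\alpha.
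\]
The coordinates of any filling current in a short marking are comparable to such a family. Conversely, every such family is comparable to the coordinates of a filling current for which the given marking is $C$-short.
\end{prop}

\begin{proof}
For the first claim, take $\varphi_\sigma(k)=\min\{F_\sigma(k),ks_P\}$ and replace $w_\alpha$ by $2G_\alpha(0)$. The claim then follows from Lemma~\ref{lem:annulus} and $F_\sigma(k)\leq(k+1)s_P$.

For the converse, concavity lets us write $\varphi_\sigma(j)=jc_\alpha+\sum_{k\geq1}m_{\sigma,k}\min\{j,k\}$ with $m_{\sigma,k}\geq0$. The hypotheses give $\sum_km_{\sigma,k}\leq s_P$ and $\sum_kkm_{\sigma,k}\leq w_\alpha$. The hyperbolic length of $\tau_{\sigma,k}$ is at most $Ck$, so
\[
\mu=\sum_\alpha(w_\alpha\alpha+c_\alpha\beta_\alpha)+\sum_{\sigma,k}m_{\sigma,k}\tau_{\sigma,k}
\]
is a current. The intersection estimates above and $c_\alpha\leq s_P\leq w_\alpha$ give $i(\mu,\alpha)\asymp c_\alpha$, $i(\mu,\beta_\alpha)\asymp w_\alpha$ and $f_\sigma\lesssim\varphi_\sigma$. The bound $f_\sigma\gtrsim\varphi_\sigma$ follows from~\eqref{eq:tau} and $f_\sigma(j)\gtrsim j\,i(\mu,\alpha)$. In particular $i(\mu,E_P)\asymp s_P$.

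A curve crossing $\alpha$ has $\mu$-length at least $w_\alpha$. A curve crossing $E_P$ but not $\partial P$ has $\mu$-length at least $i(\mu,E_P)/6$, by Lemma~\ref{lem:graph}. So $\sys(\mu)>0$, and the marking is $C$-short.
\end{proof}

\section{Projection to Teichm\"uller space}\label{sec:projection}

Fix $\epsilon_0$ smaller than the Margulis constant. Given a filling current $\mu$ and a marking $\mm$, let $X=X(\mu,\mm)$ be the hyperbolic surface on which each $\alpha$ has length $\epsilon_0\min\{1,c_\alpha/w_\alpha\}$, with twist parameters chosen to minimize the lengths of the transversals. In this section $\delta$ ranges over the pants curves and transversals of $\mm$, and $\delta\mapsto\bar\delta$ exchanges $\alpha$ and $\beta_\alpha$.

Up to bounded twisting, $\mm$ is a short marking of $X$ in the usual hyperbolic sense. Minsky's estimates for extremal length~\cite{Min96}, in the form given in~\cite[Proposition~3.1 and its proof]{LRT}, say that $\Ext_X(\alpha)\asymp\ell_X(\alpha)\asymp1/\Ext_X(\beta_\alpha)$ and that
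\begin{equation}\label{eq:minsky}
\Ext_X(\gamma)\asymp\sum_\delta\frac{i(\gamma,\delta)^2}{\Ext_X(\delta)}
\end{equation}
for every simple closed curve $\gamma$. If $\mm$ is $K$-short for $\mu$, then $c_\alpha\leq Kw_\alpha$, so
\begin{equation}\label{eq:ext}
\Ext_X(\delta)\asymp_K\frac{i(\mu,\delta)}{i(\mu,\bar\delta)}.
\end{equation}
We also use Minsky's inequality $i(\gamma,\gamma')^2\leq\Ext_X(\gamma)\Ext_X(\gamma')$ and Kerckhoff's formula $e^{2d_T(X,X')}=\sup_\gamma\Ext_X(\gamma)/\Ext_{X'}(\gamma)$ for simple closed curves; see~\cite[Sections~1 and~2]{LRT}.

\begin{prop}\label{prop:lip}
Let $\mm$ and $\mm'$ be $K$-short for $\mu$ and $\nu$, respectively. Then $X=X(\mu,\mm)$ and $X'=X(\nu,\mm')$ satisfy
\[
d_T(X,X')\leq\tfrac12\dL(\mu,\nu)+C\log K.
\]
\end{prop}

\begin{proof}
Put $d=\dL(\mu,\nu)$. For $\delta$ in $\mm$ and $\delta'$ in $\mm'$, apply Corollary~\ref{cor:dual} to each current and multiply:
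\[
i(\delta,\delta')^2\lesssim_K\frac{i(\mu,\delta')}{i(\mu,\bar\delta)}\cdot\frac{i(\nu,\delta)}{i(\nu,\bar\delta')}\leq e^d\,\frac{i(\mu,\delta)}{i(\mu,\bar\delta)}\cdot\frac{i(\nu,\delta')}{i(\nu,\bar\delta')}\asymp_Ke^d\Ext_X(\delta)\Ext_{X'}(\delta').
\]
Equation~\eqref{eq:minsky} on $X'$ now gives $\Ext_{X'}(\delta)\lesssim_Ke^d\Ext_X(\delta)$. By~\eqref{eq:minsky} on $X$ and Minsky's inequality on $X'$, every simple $\gamma$ satisfies
\[
\Ext_X(\gamma)\lesssim\sum_\delta\frac{\Ext_{X'}(\gamma)\Ext_{X'}(\delta)}{\Ext_X(\delta)}\lesssim_Ke^d\Ext_{X'}(\gamma).
\]
The result follows from Kerckhoff's formula.
\end{proof}

Choose a short marking $\mm$ for each projective filling current $\mu$, and set $\pi(\mu)=X(\mu,\mm)$. By Proposition~\ref{prop:lip}, another choice changes $\pi(\mu)$ by a bounded amount. So $\pi$ is coarsely equivariant, and Theorem~\ref{thm:model}(2) follows.

We next show that one marking serves all the currents lying over a ball in $\Teich(S)$. It will matter that $\log K$ is linear in the radius.

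\begin{prop}\label{prop:fiber}
Let $\mm$ be the chosen short marking of $\mu$, and suppose $d_T(\pi(\mu),\pi(\nu))\leq D$. Then, with $K=e^{C(D+1)}$, the marking $\mm$ is $K$-short for $\nu$, and $w_\alpha(\nu)/c_\alpha(\nu)$ is within a factor $K$ of $w_\alpha(\mu)/c_\alpha(\mu)$ for every $\alpha$.
\end{prop}

\begin{proof}
Write $\preceq$ and $\approx$ for inequality and equality up to a factor $e^{C(D+1)}$. Let $\mm'$ be the chosen short marking of $\nu$, and put $X=\pi(\mu)$ and $X'=\pi(\nu)$. Then $\Ext_X\approx\Ext_{X'}$. Let $\mathcal B$ be the set of pants curves common to $\mm$ and $\mm'$.

A pants curve of one marking that is not in $\mathcal B$ crosses a pants curve of the other. All pants curves have extremal length $\preceq1$, so by Minsky's inequality those outside $\mathcal B$ have extremal length $\approx1$. The same then holds for their transversals. Consequently, any two of these pants curves and transversals have intersection number $\preceq1$. By~\eqref{eq:ext} we also have $i(\nu,\beta'_{\alpha'})\approx i(\nu,\alpha')$ for the pants curves $\alpha'\notin\mathcal B$ of $\mm'$.

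\emph{Condition \textup{(S1)}.} Let $P$ be a pair of pants of $\mm$, and let $Y\supset P$ be a component of $S$ cut along $\mathcal B$. If $Y=P$, then $P$ is also a pair of pants of $\mm'$. Its figure-eights have comparable lengths by Lemma~\ref{lem:graph}, so (S1) for $P$ follows from the shortness of $\mm'$.

Suppose $Y\neq P$. Let $\Theta$ be the union of the pants curves of $\mm'$ interior to $Y$ and their transversals. For a side $(P',\alpha')$ of such a pants curve,
\[
i(\nu,\alpha')\leq i(\nu,E_{P'})\lesssim i(\nu,\beta'_{\alpha'})\approx i(\nu,\alpha').
\]
Since $Y$ is connected, there is a number $s$ such that all curves of $\Theta$, and all $E_{P'}$ with $P'\subset Y$, have $\nu$-length $\approx s$. Also $i(\nu,\partial Y)\preceq s$ by~\eqref{eq:words}. A closed geodesic meeting the interior of $Y$ crosses one of these $E_{P'}$ or is a power of a curve of $\Theta$. Its $\nu$-length is therefore $\succeq s$.

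It remains to show that $i(\nu,E_P)\preceq s$. The graph $\Theta$ cuts $Y$ into disks and boundary-parallel annuli. A simple arc in one of these regions with endpoints on $\Theta$ is homotopic into $\Theta$, to a path running over each edge at most twice. So a non-peripheral simple closed curve $\gamma\subset Y$ has $i(\nu,\gamma)\leq2(1+i(\gamma,\Theta))\,i(\nu,\Theta)$. It follows that the pants curves of $\mm$ interior to $Y$, and their transversals, have $\nu$-length $\preceq s$. One of these transversals meets the interior of $P$. Lemma~\ref{lem:graph} then gives $i(\nu,E_P)\preceq s$.

\emph{Condition \textup{(S2)}.} By Corollary~\ref{cor:twist}, replacing each $\beta_\alpha$ by its $\nu$-shortest twist $\beta''_\alpha=T_\alpha^{t_\alpha}\beta_\alpha$ gives a marking $\mm''$ that is $e^{C(D+1)}$-short for $\nu$. By Proposition~\ref{prop:lip}, the surface $X''=X(\nu,\mm'')$ is within $C(D+1)$ of $X'$, and so also of $X$. Comparing the extremal lengths of $\alpha$ on $X$ and $X''$, we obtain
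\[
m_\alpha:=\frac{w_\alpha(\mu)}{c_\alpha(\mu)}\approx\frac{i(\nu,\beta''_\alpha)}{c_\alpha(\nu)}.
\]
Both $\beta_\alpha$ and $\beta''_\alpha$ thus have extremal length $\approx m_\alpha$ on $X$, and $|t_\alpha|\leq i(\beta_\alpha,\beta''_\alpha)\preceq m_\alpha$. Corollary~\ref{cor:dual} for $\mm''$ gives
\[
w_\alpha(\nu)\approx i(\nu,\beta''_\alpha)+c_\alpha(\nu)|t_\alpha|\approx i(\nu,\beta''_\alpha).
\]
This proves both (S2) and the comparison of ratios.
\end{proof}

\section{Profiles of linear representations}\label{sec:linear}

Let $\Lin_N(S)$ be the set of filling currents $\mu$ such that $i(\mu,\cdot)=\ell_\rho$ for some $\rho\colon\pi_1(S)\to\PGL(N,\R)$. We represent elements of $\PGL(N,\R)$ by matrices of determinant $\pm1$. If such a matrix $M$ has spectral radius $r$ and Hilbert length $\ell$, then
\begin{equation}\label{eq:trace}
|\tr M|\leq Ne^{\ell},\qquad\ell\leq N\log r,\qquad r\lesssim\max_{1\leq m\leq N}|\tr M^m|^{1/m}.
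\end{equation}
The last inequality follows from Newton's identities.

\begin{lem}\label{lem:upper}
For $\mu\in\Lin_N(S)$, any marking and any side $\sigma=(P,\alpha)$, we have $f_\sigma(k)\lesssim s_P+\log(1+k)+kc_\alpha$.
\end{lem}

\begin{proof}
Let $A$ and $B$ represent $\rho(a)$ and $\rho(b)$. The eigenvalues $\lambda_1,\dots,\lambda_N$ of $A$ have modulus at most $e^{c_\alpha}$. Newton interpolation and the Cayley--Hamilton theorem give
\[
A^k=\sum_{j=0}^{\min\{k,N-1\}}H_{k-j}(\lambda_1,\dots,\lambda_{j+1})\,(A-\lambda_1)\cdots(A-\lambda_j),
\]
where $H_m$ is the sum of all monomials of degree $m$. Hence $A^k=\sum_{j<N}q_jA^j$ with $|q_j|\lesssim(1+k)^Ne^{kc_\alpha}$. For $m\leq N$, the trace of $(A^kB)^m$ is thus a sum of $N^m$ terms
\[
q_{j_1}\cdots q_{j_m}\tr(A^{j_1}B\cdots A^{j_m}B).
\]
These words have bounded length, so by~\eqref{eq:words} and~\eqref{eq:trace} their traces are at most $Ne^{Cs_P}$ in absolute value. Now apply the last two inequalities of~\eqref{eq:trace} to $A^kB$.
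\end{proof}

The matching lower bound comes from entropy.

\begin{lem}\label{lem:lower}
For every filling current $\mu$ and every marking, $h(\mu)f_\sigma(k)\gtrsim\log(1+k)$.
\end{lem}

\begin{proof}
Consider the words $a^{j_1}b\cdots a^{j_m}b$ with $1\leq j_i\leq k+1$. They are non-peripheral in $P$, and two of them give the same closed curve only if their exponents differ by a cyclic permutation. So they give at least $(k+1)^m/m$ closed curves. By~\eqref{eq:words} and Lemma~\ref{lem:annulus}, each word moves $x$ a $d_\mu$-distance at most $Cmf_\sigma(k)$. Let $m\to\infty$.
\end{proof}

\begin{lem}\label{lem:entropy}
Every $\mu\in\Lin_N(S)$ has $h(\mu)\leq2N^2$.
\end{lem}

\begin{proof}
In this proof $O(\cdot)$ may depend on $\rho$. Semisimplification does not change eigenvalues, so assume that $\rho$ is semisimple. Let $M_\gamma$ represent $\rho(\gamma)$. The trace form is nondegenerate on the algebra spanned by these matrices. Choose a basis $M_{u_1},\dots,M_{u_r}$ of that algebra, and a point $x\in\wt S$.

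Suppose $d_\mu(x,\gamma x)\leq R$. Then $|\tr(M_\gamma^{\pm1}M_{u_j})|=O(e^R)$ for all $j$ by~\eqref{eq:trace}, so $\|M_\gamma^{\pm1}\|=O(e^R)$. If $\gamma'\neq\gamma$, then $M_\gamma^{-1}M_{\gamma'}$ has Hilbert length at least $\sys(\mu)$, and so lies a definite distance from the identity. Hence $\|M_\gamma-M_{\gamma'}\|^{-1}=O(e^R)$. Comparing volumes in $\R^{N^2}$ shows that there are $O(e^{2N^2R})$ such $\gamma$. Every closed curve of $\mu$-length at most $R$ has a representative whose axis meets a fixed compact set, and which therefore moves $x$ by at most $R+O(1)$. The bound follows.
\end{proof}

\begin{prop}\label{prop:profile}
Let $\mu\in\Lin_N(S)$. In every marking, and for every side $\sigma=(P,\alpha)$,
\begin{equation}\label{eq:profile}
s_P\gtrsim1\qquad\text{and}\qquad f_\sigma(k)\asymp s_P+\log k+kc_\alpha.
\end{equation}
The same holds for the coordinates of the entropy one current $h(\mu)\mu$.
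\end{prop}

\begin{proof}
Since $h(\mu)\lesssim1$, both currents have entropy $\lesssim1$ and both satisfy the conclusion of Lemma~\ref{lem:upper}. Lemma~\ref{lem:lower} gives $f_\sigma(k)\gtrsim\log(1+k)$ for both, and $k=1$ gives $s_P\gtrsim1$. Finally, $f_\sigma(k)\gtrsim s_P+kc_\alpha$ by Lemma~\ref{lem:annulus}.
\end{proof}

\begin{defi}
Given a marking $\mm$, a family $(c_\alpha,s_P,w_\alpha)$ of positive numbers is \textbf{admissible} if, for every side $(P,\alpha)$,
\[
s_P\geq\max\{1,c_\alpha\},\qquad w_\alpha\geq\max\{s_P,\log(1/c_\alpha)\}.
\]
A filling current is \textbf{$K$-modeled} on this family if $\mm$ is $K$-short for it, and the lengths of $\alpha$, $\beta_\alpha$ and $\tau_{\sigma,k}$ are within a factor $K$ of $c_\alpha$, $w_\alpha$ and $s_P+\log k+kc_\alpha$, respectively.
\end{defi}

\begin{cor}\label{cor:admissible}
Every $\mu\in\Lin_N(S)$ is $C$-modeled on an admissible family for some marking.
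\end{cor}

\begin{proof}
Take the coordinates of $\mu$ in a short marking. We know that $c_\alpha\leq s_P$ and $1\lesssim s_P\lesssim w_\alpha$. If $c_\alpha<1$, put $k=\lceil1/c_\alpha\rceil$. Then~\eqref{eq:profile} and Lemma~\ref{lem:annulus} give
\[
\log(1/c_\alpha)\lesssim f_\sigma(k)\lesssim w_\alpha+kc_\alpha\lesssim w_\alpha.
\]
Multiplying the $s_P$, and then the $w_\alpha$, by suitable constants yields an admissible family.
\end{proof}

\section{Realization by Hitchin representations}\label{sec:realize}

\begin{prop}\label{prop:realize}
Let $n\geq3$. For every marking and every admissible family $(c_\alpha,s_P,w_\alpha)$, there is $\rho\in\Hit_n(S)$ such that $\mu_\rho$ is $C$-modeled on that family.
\end{prop}

\begin{proof}
We first adjust the pairs of pants and then the way they are glued.

\smallskip\noindent\textbf{Step 1: circumferences and sizes.}
Start from a Fuchsian representation with $\ell_\rho(\alpha)=c_\alpha$ for all $\alpha$. A figure-eight in a hyperbolic pair of pants with suitably ordered boundary lengths $l_1,l_2,l_3$ has length $l$, where
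\[
\cosh(l/2)=2\cosh(l_1/2)\cosh(l_2/2)+\cosh(l_3/2).
\]
Admissibility therefore gives $\ell_\rho(E_P)\leq C_1s_P$ for a constant $C_1$. Keep the eigenvalue data fixed. By (H3), $\ell_\rho(E_P)$ is then an unbounded continuous function of the internal parameter of $P$ alone. By the intermediate value theorem we can arrange that $\ell_\rho(E_P)=C_1s_P$ for every $P$.

\smallskip\noindent\textbf{Step 2: bending.}
Fix $\alpha$, and use the notation $P,Q,a,x,y$ of Section~\ref{sec:markings}. Let $b\in\pi_1(P)$ and $b'\in\pi_1(Q)$ be the second generators attached to the two sides of $\alpha$. In a suitable basis $\rho(a)$ is represented by a diagonal matrix $A$, whose entries $\lambda_1>\dots>\lambda_n$ form a geometric progression from $e^{c_\alpha/2}$ to $e^{-c_\alpha/2}$. Let $B$ and $B'$ represent $\rho(b)$ and $\rho(b')$. The coordinate projections are
\[
p_i=\prod_{j\neq i}\frac{A-\lambda_j}{\lambda_i-\lambda_j}.
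\]
They are polynomials in $A$ of degree less than $n$. Their coefficients are at most $e^{Cw_\alpha}$ in absolute value, because $w_\alpha\geq\max\{1,c_\alpha,\log(1/c_\alpha)\}$.

Let $\mathfrak a$ be the space of traceless diagonal matrices. For $u\in\mathfrak a$, let $\rho_u$ be obtained by bending $\rho$ along $\alpha$ by $e^u$. That is, split $\pi_1(S)$ over $\langle a\rangle$, and conjugate the second factor by $e^u$ if $\alpha$ separates, or multiply the stable letter by $e^u$ if it does not. In either case $\rho_u$ equals $\rho$ on $\pi_1(P)$ and $e^u\rho\,e^{-u}$ on $\pi_1(Q)$. Each $\rho_u$ is Hitchin, and curves disjoint from $\alpha$ keep their lengths. Adding $\log A$ to $u$ amounts to precomposing with $T_\alpha^{\pm1}$. Write $\ell_u$ for $\ell_{\rho_u}$, and put
\[
H(u)=\min_{t\in\Z}\ell_u(T_\alpha^t\beta_\alpha)=\min_{t\in\Z}\ell_{u+t\log A}(\beta_\alpha).
\]

\smallskip\noindent\textbf{Step 3: $H$ is continuous and unbounded.}
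We claim that $u\mapsto\ell_u(\beta_\alpha)$ is proper on $\mathfrak a$. On a set where it is bounded, Lemma~\ref{lem:annulus}(4) bounds the distance from $x$ to $y$ in the pseudometric of $\mu_{\rho_u}$. By~\eqref{eq:words}, the elements $a^pba^qb'$ with $0\leq p,q<n$ then have bounded lengths, and so bounded traces. Hence the numbers
\[
\tr(p_iBp_je^uB'e^{-u})=B_{ij}B'_{ji}\,e^{u_j-u_i}
\]
are bounded. By (H2), the line $\zeta^1(ba^+)$ is not contained in $\zeta^{j-1}(a^+)\oplus\zeta^{n-j}(a^-)$. This says that $B_{j1}\neq0$ for all $j$. The contragredient of $\rho$ is conjugate to a Hitchin representation, and it sends $a^{-1}$ to $A$ and $b^{-1}$ to the transpose of $B$. So $B_{1j}\neq0$ as well. The same holds for $B'$. It follows that all $|u_j-u_1|$ are bounded, which proves the claim.

Thus $H$ descends to a continuous proper function on $\mathfrak a/\Z\log A$. This quotient is noncompact because $n\geq3$, so $H$ is unbounded.

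\smallskip\noindent\textbf{Step 4: $\inf H\lesssim w_\alpha$.}
For $m\leq n$ and any indices $i_1,\dots,i_m$,
\[
B_{i_1i_2}B_{i_2i_3}\cdots B_{i_mi_1}=\tr(p_{i_1}Bp_{i_2}B\cdots p_{i_m}B).
\]
Expand the projections as polynomials in $A$. By~\eqref{eq:words} and~\eqref{eq:trace}, this product is at most $M=e^{Cw_\alpha}$ in absolute value. Give the directed edge $i\to j$ the weight $|B_{ij}|/M$. The product of the weights along any simple cycle, and hence along any cycle, is at most $1$.

Let $z_i\in[1,\infty)$ be the largest product of weights along a path starting at $i$, the empty path included. Then $|B_{ij}|z_j/z_i\leq M$. So $Z=\operatorname{diag}(z_i)$ makes all entries of $Z^{-1}BZ$ at most $M$ in absolute value. Choose $Z'$ for $B'$ in the same way, and take $e^u$ proportional to $ZZ'^{-1}$. Then $\rho_u(bb')$ is conjugate to $(Z^{-1}BZ)(Z'^{-1}B'Z')$, and so $\ell_u(bb')\lesssim w_\alpha$.

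The curve $bb'$ crosses $\alpha$. Indeed, in the tree dual to $\alpha$, the elements $b$ and $b'$ fix opposite ends of an edge and neither fixes that edge, so $bb'$ is hyperbolic. Lemma~\ref{lem:annulus}(5) now gives $H(u)\lesssim w_\alpha$.

\smallskip\noindent\textbf{Step 5: conclusion.}
Let $C_2$ be a large constant. By Steps 3 and 4 there is $u$ with $H(u)=C_2w_\alpha$. After adding a multiple of $\log A$ we also have $\ell_u(\beta_\alpha)=C_2w_\alpha$. This bending does not change the lengths of the pants curves, of the figure-eights, or of the curves $T_{\alpha'}^t\beta_{\alpha'}$ with $\alpha'\neq\alpha$. We may therefore carry it out along each pants curve in turn. Call the result $\rho$.

Let $C_3$ be the constant of Lemma~\ref{lem:annulus}(5), and take $C_2\geq4C_1C_3$. A curve $\gamma$ crossing $\alpha$ satisfies $C_2w_\alpha\leq C_3(\ell_\rho(\gamma)+2C_1w_\alpha)$, so $\ell_\rho(\gamma)\geq C_2w_\alpha/2C_3$. This gives (S2). Since $w_\alpha\geq s_P$, it also gives (S1) for curves crossing $\partial P$. For curves inside $P$, (S1) follows from Lemma~\ref{lem:graph}. The profiles have the required form by Proposition~\ref{prop:profile}.
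\end{proof}

\subsection{Proof of Theorem~\ref{thm:collapse}}
Let $\mu\in\Lin_N(S)$ be the current of $\rho$; for Hitchin $\rho$ it exists by (H1). By Corollary~\ref{cor:admissible}, $\mu$ is $C$-modeled on an admissible family. By Proposition~\ref{prop:realize}, there is $\rho'\in\Hit_n(S)$ such that $\mu_{\rho'}$ is $C$-modeled on the same family. The two currents share a $C$-short marking and give comparable lengths to its test curves. Corollary~\ref{cor:test} then bounds both $\Dil(\mu,\mu_{\rho'})$ and $\Dil(\mu_{\rho'},\mu)$.\qed

\section{Rank and asymptotic dimension of Hitchin components}\label{sec:rank}

\subsection{Upper bounds}
Let $\mathcal X$ be the image of $\Lin_N(S)$ in $\PCf(S)$. We represent its points by currents of entropy one. For a marking $\mm$, define
\[
\Phi_\mm\colon\mathcal X\to\R^{5g-5},\qquad\Phi_\mm(\nu)=\bigl((\log c_\alpha(\nu))_\alpha,(\log s_P(\nu))_P\bigr).
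\]
For a vector $v$, let $\osc(v)$ be its largest entry minus its smallest. This is a norm on the quotient by the constant vectors.

\begin{lem}\label{lem:chart}
Let $\mm$ be the chosen short marking of $\mu$. Suppose that $\nu,\nu'\in\mathcal X$ project within distance $D$ of $\pi(\mu)$, and put $v=\Phi_\mm(\nu)-\Phi_\mm(\nu')$. Then
\begin{equation}\label{eq:chart1}
\|v\|_\infty\leq\dL(\nu,\nu')\leq2\|v\|_\infty+C(D+1).
\end{equation}
If both currents satisfy $s_P/c_\alpha\leq M$ for all sides $(P,\alpha)$, then
\begin{equation}\label{eq:chart2}
\osc(v)\leq\dL(\nu,\nu')\leq\osc(v)+C(D+1)+2\log(1+\log M).
\end{equation}
\end{lem}

\begin{proof}
The lower bounds follow from~\eqref{eq:normalized} and the definition of $\dL$. By Proposition~\ref{prop:fiber} and Corollary~\ref{cor:test}, both dilatations can be computed on the test curves of $\mm$, up to a factor $e^{C(D+1)}$. Up to such a factor, the ratio of the widths at $\alpha$ also equals the ratio of the circumferences. By~\eqref{eq:profile}, the ratio of the profiles is at most $Ce^{\|v\|_\infty}$ in either direction. This proves~\eqref{eq:chart1}.

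For~\eqref{eq:chart2}, note that $\log k\leq\log(s_P/c_\alpha)+kc_\alpha/s_P$. Since $s_P\gtrsim1$, this gives
\[
s_P+kc_\alpha\lesssim f_\sigma(k)\lesssim(1+\log M)(s_P+kc_\alpha).
\]
Hence $\log\Dil(\nu',\nu)\leq\max_jv_j+C(D+1)+\log(1+\log M)$. Add this to the symmetric inequality.
\end{proof}

\begin{prop}\label{prop:upper}
We have $\rank(\mathcal X)\leq8g-8$, $\rankF(\mathcal X)\leq8g-9$ and $\adim(\mathcal X)\leq D_g+5g-5$.
\end{prop}

\begin{proof}
By~\eqref{eq:chart1}, the preimages in $\mathcal X$ of the balls of radius $D$ in $\Teich(S)$ embed quasi-isometrically in $\R^{5g-5}$, with constants independent of the ball. The last claim follows from (D4).

Suppose $\rank(\mathcal X)\geq m$. By (D1), there is a bilipschitz $m$-cube $\mathcal Q$ in an asymptotic cone of $\mathcal X$, with ultrafilter $\omega$ and scales $R_j$. The map $\pi$ induces a Lipschitz map from $\mathcal Q$ to an asymptotic cone of $(\Teich(S),d_T)$. By (D2), its image has dimension at most $3g-3$.

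Fix a point $(\mu_j)$ of $\mathcal Q$, and let $\mm_j$ be the chosen short marking of $\mu_j$. Every point $(\nu_j)$ in the same fiber has $d_T(\pi(\mu_j),\pi(\nu_j))/R_j\to_\omega0$. By~\eqref{eq:chart1}, the map
\begin{equation}\label{eq:conechart}
(\nu_j)\longmapsto\lim_\omega\frac{\Phi_{\mm_j}(\nu_j)-\Phi_{\mm_j}(\mu_j)}{R_j}
\end{equation}
is a well-defined bilipschitz embedding of that fiber in $\R^{5g-5}$. By (D3), $m\leq(3g-3)+(5g-5)$.

Now suppose $\rankF(\mathcal X)\geq m$, so that the cone can be based at a fixed current $\eta$. Fix a filling closed curve $\gamma_0$; it crosses every figure-eight. For $(\nu_j)$ as above, $\mm_j$ is $K_j$-short for $\nu_j$ with $(\log K_j)/R_j\to_\omega0$. By (S1),
\[
\frac{s_P(\nu_j)}{c_\alpha(\nu_j)}\leq K_j\frac{i(\nu_j,\gamma_0)}{i(\nu_j,\alpha)}\leq K_je^{\dL(\eta,\nu_j)}\frac{i(\eta,\gamma_0)}{\sys(\eta)}.
\]
So~\eqref{eq:chart2} applies to any two points of the fiber with $\log M=O(R_j)$, and its error terms vanish in the cone. Therefore~\eqref{eq:conechart} embeds the fiber isometrically in the quotient of $\R^{5g-5}$ by the constant vectors. By (D3), $m\leq(3g-3)+(5g-6)$.
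\end{proof}

\subsection{Lower bounds}
Let $n\geq3$ and fix a marking $\mm$.

\begin{lem}\label{lem:flat}
We have $\rankF(\Hit_n(S))\geq8g-9$.
\end{lem}

\begin{proof}
Let $V\subset\R^{8g-8}$ be the set of vectors $(\log c_\alpha,\log s_P,\log w_\alpha)$ with $c_\alpha\leq s_P\leq w_\alpha$ for all sides. Modulo constant vectors, $V$ is a convex cone with nonempty interior in $\R^{8g-9}$, so it contains a linear copy of $\R_+^{8g-9}$.

Represent each class by a vector $v$ with nonnegative entries. The corresponding family is admissible, and Proposition~\ref{prop:realize} gives a representation $\rho_v$ modeled on it. Since $c_\alpha\geq1$, its profiles are comparable to $s_P+kc_\alpha$. Corollary~\ref{cor:test} gives $|\dL(\rho_v,\rho_{v'})-\osc(v-v')|\leq C$.
\end{proof}

\begin{lem}\label{lem:cube}
Let $\mathcal H\subset\Hh^2$ be a horoball. The spaces $[0,R]^{5g-5}\times\mathcal H^{3g-3}$ embed quasi-isometrically in $\Hit_n(S)$, with constants independent of $R$.
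\end{lem}

\begin{proof}
Put $L=e^R$, and identify $\mathcal H$ with $\{(t,m):m\geq Le^L\}$ in the upper half-plane. It suffices to define the embedding at points with $t\in\Z$. Given $x_P,y_\alpha\in[0,R]$ and $(t_\alpha,m_\alpha)\in\mathcal H$, put
\[
s_P=e^{x_P},\qquad c_\alpha=e^{y_\alpha-L},\qquad w_\alpha=m_\alpha c_\alpha.
\]
This family is admissible, since $e^{-L}\leq c_\alpha\leq1\leq s_P\leq L\leq w_\alpha$. Apply Proposition~\ref{prop:realize} to it, using the marking obtained from $\mm$ by replacing each $\beta_\alpha$ with $T_\alpha^{t_\alpha}\beta_\alpha$.

Let $\rho$ and $\rho'$ be two representations obtained in this way. For $k=\lceil e^{L/2}\rceil$ we have $s_P+\log k+kc_\alpha\asymp L$, whatever the parameters. So $\rho$ and $\rho'$ give comparable lengths to $\tau_{\sigma,k}$, and both dilatations are $\gtrsim1$. Let $\Delta$ be the supremum of $|\log(\ell_{\rho'}(\delta)/\ell_\rho(\delta))|$ over the test curves of the two markings. By Corollary~\ref{cor:test},
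\[
\Delta-C\leq\dL(\rho,\rho')\leq2\Delta+C.
\]
The pants curves and the profiles contribute $\max\{|x_P-x'_P|,|y_\alpha-y'_\alpha|\}$ to $\Delta$, up to a bounded error. By Corollary~\ref{cor:dual}, the two transversals of $\alpha$ contribute the absolute values of the logarithms of
\[
\frac{c'_\alpha}{c_\alpha}\cdot\frac{m'_\alpha+|t_\alpha-t'_\alpha|}{m_\alpha}\qquad\text{and}\qquad\frac{c_\alpha}{c'_\alpha}\cdot\frac{m_\alpha+|t_\alpha-t'_\alpha|}{m'_\alpha}.
\]
Suppose $m_\alpha\leq m'_\alpha$, and put $r=\log\bigl((m'_\alpha+|t_\alpha-t'_\alpha|)/m_\alpha\bigr)$. The larger of these two contributions is within $|y_\alpha-y'_\alpha|$ of $r$. The hyperbolic distance from $(t_\alpha,m_\alpha)$ to $(t'_\alpha,m'_\alpha)$ lies between $r-C$ and $2r+C$. Thus $\Delta$ agrees with the product distance up to uniform multiplicative and additive errors.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:rank} and Corollary~\ref{cor:teich}}
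The upper bounds follow from (H1) and Proposition~\ref{prop:upper}, with $N=n$ for the theorem and $N=2$ for the corollary. Lemma~\ref{lem:flat} gives the lower bound on flat rank. Since $\mathcal H$ contains a geodesic ray, Lemma~\ref{lem:cube} gives $\rank(\Hit_n(S))\geq8g-8$.

Finally, let $d=\adim(\Hit_n(S))$. By Lemma~\ref{lem:cube}, arbitrarily large balls of $\R^{5g-5}\times(\Hh^2)^{3g-3}$ embed in $\Hit_n(S)$ with uniform constants. Pull back a uniformly bounded cover by $d+1$ widely separated families, and thicken it slightly. This gives open covers of these balls with multiplicity at most $d+1$ and uniformly bounded mesh. The inverse of the exponential map is a $1$-Lipschitz homeomorphism from each ball to the Euclidean ball of the same radius. After rescaling, the unit ball of $\R^{11g-11}$ has arbitrarily fine open covers of multiplicity at most $d+1$. Hence $d\geq11g-11$.\qed

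\section{Quasi-isometries of the space of filling currents}\label{sec:qi}

For a filling current $\mu$, let $M(\mu)=\max_\alpha w_\alpha/c_\alpha$, computed in its chosen short marking. We show that this quantity is controlled by the number of separated points in a ball about $\mu$. Fix an orbit $\mathcal O\subset\PCf(S)$ of $\MCG^\pm(S)$.

\begin{lem}\label{lem:thick}
For every $M$, the set $\{\mu:M(\mu)\leq M\}$ lies in a bounded neighborhood of $\mathcal O$.
\end{lem}

\begin{proof}
For such $\mu$ we have $c_\alpha\leq s_P\lesssim w_\alpha\leq Mc_\alpha$ on every side. Since $S$ is connected, all these numbers are comparable to a single number $s$, with constants depending on $M$. Since $kc_\alpha\leq F_\sigma(k)\leq2ks_P$ for $k\geq1$, the profiles are comparable to $ks$. By Corollary~\ref{cor:test}, the currents that have a given short marking, and satisfy $w_\alpha\leq Mc_\alpha$ in it, form a bounded set. There are finitely many orbits of markings, so the lemma follows.
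\end{proof}

\begin{lem}\label{lem:thin}
Let $q\geq2$ be an integer. The ball of radius $\log q+C$ about any $\mu\in\PCf(S)$ contains at least $\log M(\mu)/(2\log q)$ points at pairwise distance at least $\log q-C$.
\end{lem}

\begin{proof}
Let $\sigma=(P,\alpha)$ be a side with $w_\alpha/c_\alpha=M(\mu)$, and write $F=F_\sigma$ and $\tau_k=\tau_{\sigma,k}$. For each $k\in\{1,q^2,q^4,\dots\}$ with $k\leq M(\mu)$, put
\[
\nu_k=\mu+q\,\frac{F(k)}k\,\tau_k.
\]
We claim that $\frac{F(k)}k\,i(\tau_k,\delta)\lesssim i(\mu,\delta)$ for every test curve $\delta$. For $\delta=\tau_j$ this follows from~\eqref{eq:tau}, because $F$ is concave and nondecreasing. For $\delta=\beta_\alpha$ it follows from~\eqref{eq:tau} and $F(k)\lesssim w_\alpha+kc_\alpha\leq2w_\alpha$. For any other $\delta$, the number $i(\tau_k,\delta)$ is bounded, and it vanishes unless $\delta$ crosses $E_P$. In that case $F(k)/k\leq2s_P\lesssim i(\mu,\delta)$. This proves the claim, and Corollary~\ref{cor:test} gives $\dL(\mu,\nu_k)\leq\log q+C$.

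Now take two of these indices $j<k$, so that $j/k\leq q^{-2}$. If $F(j)\leq F(k)/q$, then
\[
i(\nu_j,\tau_k)\lesssim F(k)+qF(j)\lesssim F(k),\qquad i(\nu_k,\tau_k)\gtrsim qF(k).
\]
If $F(j)>F(k)/q$, then
\[
i(\nu_k,\tau_j)\lesssim F(j)+qF(k)j/k\lesssim F(j),\qquad i(\nu_j,\tau_j)\gtrsim qF(j).
\]
Since $\nu_j$ and $\nu_k$ give $\alpha$ the same length, $\dL(\nu_j,\nu_k)\geq\log q-C$ in both cases.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:qi}}
Let $\Psi\colon\PCf(S)\to\PCf(S')$ be a quasi-isometry with quasi-inverse $\Psi'$, and let $\mathcal O'$ be an orbit of $\MCG^\pm(S')$. Choose $q$ so large that $\Psi'$ sends points at distance at least $\log q-C$ to points at distance at least $1$.

For $\mu\in\mathcal O$, apply Lemma~\ref{lem:thin} at $\Psi(\mu)$ and then apply $\Psi'$. We obtain a $1$-separated set of at least $\log M(\Psi(\mu))/(2\log q)$ points in a ball of fixed radius about $\mu$. These balls are compact and mutually isometric, so $M\circ\Psi$ is bounded on $\mathcal O$. By Lemma~\ref{lem:thick}, $\Psi(\mathcal O)$ lies in a bounded neighborhood of $\mathcal O'$. In the same way, $\Psi'(\mathcal O')$ lies in a bounded neighborhood of $\mathcal O$.

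Both actions are metrically proper, so the orbit maps are coarse embeddings. Hence $\Psi$ induces a coarse equivalence $\MCG^\pm(S)\to\MCG^\pm(S')$, which is a quasi-isometry because the groups are finitely generated. The mapping class group in genus $g$ has rank $3g-3$~\cite{BM}, so the genera agree. The converse is clear. When $S=S'$, the rigidity theorem of Behrstock--Kleiner--Minsky--Mosher~\cite[Theorem~1.1]{BKMM} says that every self quasi-isometry of $\MCG^\pm(S)$ is at bounded distance from left multiplication by some $\phi$. So $\Psi$ is at bounded distance from $\phi$ on $\mathcal O$. Any other orbit lies in a bounded neighborhood of $\mathcal O$, which completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{BHS} J.~Behrstock, M.~Hagen and A.~Sisto, \emph{Asymptotic dimension and small-cancellation for hierarchically hyperbolic spaces and groups}, Proc. London Math. Soc. 114 (2017).

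\bibitem{BKMM} J.~Behrstock, B.~Kleiner, Y.~Minsky and L.~Mosher, \emph{Geometry and rigidity of mapping class groups}, Geom. Topol. 16 (2012).

\bibitem{BM} J.~Behrstock and Y.~Minsky, \emph{Dimension and rank for mapping class groups}, Ann. of Math. 167 (2008).

\bibitem{BBF} M.~Bestvina, K.~Bromberg and K.~Fujiwara, \emph{Constructing group actions on quasi-trees and applications to mapping class groups}, Publ. Math. IH\'ES 122 (2015).

\bibitem{Bon} F.~Bonahon, \emph{The geometry of Teichm\"uller space via geodesic currents}, Invent. Math. 92 (1988).

\bibitem{BD} F.~Bonahon and G.~Dreyer, \emph{Parameterizing Hitchin components}, Duke Math. J. 163 (2014).

\bibitem{Bow} B.~Bowditch, \emph{Large-scale rank and rigidity of the Teichm\"uller metric}, J. Topol. 9 (2016).

\bibitem{BDLM} N.~Brodskiy, J.~Dydak, M.~Levin and A.~Mitra, \emph{A Hurewicz theorem for the Assouad--Nagata dimension}, J. London Math. Soc. 77 (2008).

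\bibitem{BIPP} M.~Burger, A.~Iozzi, A.~Parreau and M.~B. Pozzetti, \emph{Currents, systoles, and compactifications of character varieties}, Proc. London Math. Soc. 123 (2021).

\bibitem{CDPW} L.~Carvajales, X.~Dai, R.~Potrie and A.~Wienhard, \emph{Thurston's asymmetric metrics for Anosov representations}, Groups Geom. Dyn.

\bibitem{CG} S.~Choi and W.~Goldman, \emph{Convex real projective structures on closed surfaces are closed}, Proc. Amer. Math. Soc. 118 (1993).

\bibitem{CR} Y.-E. Choi and K.~Rafi, \emph{Comparison between Teichm\"uller and Lipschitz metrics}, J. London Math. Soc. 76 (2007).

\bibitem{Dur} M.~Durham, \emph{The asymptotic geometry of the Teichm\"uller metric: dimension and rank}, arXiv:1501.00200.

\bibitem{EM} V.~Erlandsson and G.~Mondello, \emph{Ergodic invariant measures on the space of geodesic currents}, Ann. Inst. Fourier 72 (2022).

\bibitem{EMR} A.~Eskin, H.~Masur and K.~Rafi, \emph{Large-scale rank of Teichm\"uller space}, Duke Math. J. 166 (2017).

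\bibitem{Gup} S.~Gupta, \emph{Length-convexity and domination for Hitchin representations}, arXiv:2610.24606.

\bibitem{HW} W.~Hurewicz and H.~Wallman, \emph{Dimension Theory}, Princeton University Press, 1941.

\bibitem{Lab} F.~Labourie, \emph{Anosov flows, surface groups and curves in projective space}, Invent. Math. 165 (2006).

\bibitem{LRT} A.~Lenzhen, K.~Rafi and J.~Tao, \emph{Bounded combinatorics and the Lipschitz metric on Teichm\"uller space}, Geom. Dedicata 159 (2012).

\bibitem{MGS} D.~Mart\'inez-Granado and J.~Sapir, \emph{Large-scale rank and geometry of the Lipschitz metric on geodesic currents}, arXiv preprint, October 2026.

\bibitem{MZ} G.~Martone and T.~Zhang, \emph{Positively ratioed representations}, Comment. Math. Helv. 94 (2019).

\bibitem{Min96} Y.~Minsky, \emph{Extremal length estimates and product regions in Teichm\"uller space}, Duke Math. J. 83 (1996).

\bibitem{Raf} K.~Rafi, \emph{Thick-thin decomposition for quadratic differentials}, Math. Res. Lett. 14 (2007).

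\bibitem{Sap1} J.~Sapir, \emph{An extension of the Thurston metric to projective filling currents}, arXiv:2210.08130.

\bibitem{Sap2} J.~Sapir, \emph{A length comparison theorem for geodesic currents}, arXiv:2210.00925.

\bibitem{Tho} N.~Tholozan, \emph{Volume entropy of Hilbert metrics and length spectrum of Hitchin representations into $\PSL(3,\R)$}, Duke Math. J. 166 (2017).

\bibitem{Zha} T.~Zhang, \emph{Degeneration of Hitchin representations along internal sequences}, Geom. Funct. Anal. 25 (2015).

\end{thebibliography}
\end{document}
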